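\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[P\'olya's inequality with density in high dimensions]{P\'olya's inequality for Neumann eigenvalues with density in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Neumann eigenvalues of $(-\Delta)^m$ with a mass density on bounded open subsets of $\R^N$. We prove that, for all domains, densities and energies, the number of eigenvalues is at least $1-O(N^{-\delta})$ times the Weyl term of the mean density, for any $\delta<1/2$. This determines asymptotically the best constant in the upper bounds with mass constraint of Colbois and Provenzano. In particular, P\'olya's conjecture for the Neumann Laplacian holds up to a factor in the counting function which tends to one as $N\to\infty$, whereas Kr\"oger's bound gives the factor $2/(N+2)$. In high dimensions we also prove P\'olya's inequality, with no loss, for the first $(cN)^{N/2}$ eigenvalues of every domain and every density.
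\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a bounded open subset of $\R^N$ and let $\rho$ be a positive mass density on $\Omega$. This paper concerns the eigenvalues $0=\mu_1[\rho]\leq\mu_2[\rho]\leq\cdots$ of the equation
\begin{equation}\label{problem}
(-\Delta)^mu=\mu\rho u
\end{equation}
with Neumann boundary conditions. When $N=2$ this is a model for a free membrane ($m=1$) or a free plate ($m=2$). We look for the smallest number $K$ such that
\begin{equation}\label{K}
\mu_{j+1}[\rho]\leq(2\pi)^{2m}\frac{|\Omega|}{\int_\Omega\rho\,dx}\left(\frac{Kj}{\omega_N|\Omega|}\right)^{\frac{2m}{N}}
\end{equation}
for all $\Omega$, $\rho$ and $j\geq1$, where $\omega_N$ is the volume of the unit ball. Weyl's law for $\rho\equiv1$ forces $K\geq1$. Inequality \eqref{K} says that the number of eigenvalues below any energy is at least $1/K$ times the number predicted by Weyl's law for the homogeneous body of the same mass.

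For $m=1$ and $\rho\equiv1$, the assertion that \eqref{K} holds with $K=1$ is P\'olya's conjecture. It is known for tiling domains \cite{polya,kellner}, for certain products \cite{laptev} and for the disc \cite{flps}. For arbitrary domains it is known, as far as we are aware, only for $j=1$ \cite{weinberger} and $j=2$ \cite{bh}. (A general proof was announced in \cite{liu}, but later work treats the conjecture as open.) The classical bound valid for all domains and all indices is due to Kr\"oger \cite{kroger}, who obtained $K=(N+2)/2$. For higher order operators the same method gives $K=(N+2m)/(2m)$, see \cite{laptev}. These bounds therefore detect a vanishing fraction of the spectrum when $N$ is large. We refer to \cite{wx} for recent progress on the Dirichlet conjecture.

For variable densities, Colbois and El Soufi \cite{ce} proved that $K$ is finite when $m=1$ and $N\geq2$, by the method of \cite{korevaar,gny}. Colbois and Provenzano \cite{cp} then showed that $K$ is finite if and only if $N\geq2m$. The constants in these results come from a decomposition into annuli and bear no relation to Weyl's law. The optimal value for $m=1$, $N=2$ is $K=2$ \cite{knpp,gkl}, so that in the plane P\'olya's inequality fails for densities. For the lowest eigenvalues in higher dimensions we refer to \cite{vinokurov}.

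We prove that the loss disappears as the dimension grows. For fixed $m$ and $\delta<1/2$, and all large $N$, the optimal constant satisfies
\begin{equation}\label{result}
1\leq K\leq1+N^{-\delta}
\end{equation}
(see Theorem \ref{main}). This is new already for the Laplacian with $\rho\equiv1$. In words:

{\it ``In high dimension, no choice of the shape or of the distribution of mass can remove more than a vanishing fraction of the eigenvalues predicted by Weyl's law''.}

Our second result has no loss at all (see Theorem \ref{exact}):

{\it ``In high dimension, P\'olya's inequality, that is, \eqref{K} with $K=1$, holds for all domains, all densities and all $j\leq(cN)^{N/2}$''.}

We do not prove P\'olya's conjecture for all $j$ in any fixed dimension, and we have not computed the dimension from which our results apply.

As in \cite{kroger}, we start from plane waves, which give a sharp bound for sums of eigenvalues. Kr\"oger's factor arises when one passes from sums to the counting function. We replace this step by a virial identity for a band-limited version of \eqref{problem}. The identity belongs to the family of commutator sum rules used in \cite{hs,lp}, and its remainder is bounded by the geometric mean of two double commutators, one with the position and one with the momentum. The latter is small for a geometric reason: the unit ball of $\R^N$ has a substantial intersection with its translate by $q$ only if $|q|$ is at most of order $N^{-1/2}$. Hence neither the boundary nor the density can change much the momentum of a typical wave.

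Section \ref{sec:prel} fixes the notation. In Section \ref{sec:mass} we prove \eqref{result}: we discard the concentrated part of the mass in Subsection \ref{sub:conc}, derive the virial inequality in Subsection \ref{sub:virial}, estimate its remainder in Subsection \ref{sub:rem} and conclude in Subsection \ref{sub:end}. Section \ref{sec:exact} deals with the case $K=1$. Appendix \ref{app} contains the commutator inequalities.

\section{Preliminaries and notation}\label{sec:prel}

We assume no regularity of the bounded open set $\Omega$, and denote by $\chi$ its characteristic function. Let $\mathcal R$ be the set of $\rho\in L^\infty(\Omega)$ with positive essential infimum. We put
$$
|D^ru|^2:=\sum_{|\alpha|=r}\frac{r!}{\alpha!}|\partial^\alpha u|^2
$$
and, for $\rho\in\mathcal R$,
\begin{equation}\label{minmax}
\mu_j[\rho]:=\inf_{\substack{L\subset H^m(\Omega)\\ \dim L=j}}\ \sup_{0\neq u\in L}\frac{\int_\Omega|D^mu|^2dx}{\int_\Omega\rho|u|^2dx}.
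\end{equation}
These are the Neumann eigenvalues of \eqref{problem} whenever $H^m(\Omega)$ embeds compactly in $L^2(\Omega)$. The energy in \cite{cp} is written without the coefficients $r!/\alpha!$. It is smaller than ours, so our upper bounds apply to it as well.

For $V=\mu\rho$ with $\mu>0$, extended by zero outside $\Omega$, let $n(V)$ be the maximal dimension of a subspace of $H^m(\Omega)$ on which the form
\begin{equation}\label{form}
\int_\Omega\left(V|u|^2-|D^mu|^2\right)dx
\end{equation}
is positive definite. By \eqref{minmax},
\begin{equation}\label{count}
n(\mu\rho)>j\quad\Longrightarrow\quad\mu_{j+1}[\rho]\leq\mu.
\end{equation}
We compare $n(V)$ with
$$
W(V):=\frac{\omega_N|\Omega|}{(2\pi)^N}\left(\frac1{|\Omega|}\int_\Omega V\,dx\right)^{\frac N{2m}}.
$$
Both numbers are unchanged if $\Omega$ and $V$ are replaced by $k\Omega$ and $k^{-2m}V(\cdot/k)$. Thus we can always arrange that $\int_\Omega V\,dx=|\Omega|$.

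We write $\hat f(q)=\int e^{-iq\cdot x}f(x)\,dx$, and work with operators on the space $L^2(\R^N)$ of functions of the frequency $\xi$. A function of $\xi$ is identified with the corresponding multiplication operator, and $\partial_k=\partial/\partial\xi_k$. For $f$ bounded and compactly supported, let $T_f$ and $P_r$ have the kernels
$$
(2\pi)^{-N}\hat f(\xi-\eta),\qquad(2\pi)^{-N}(\xi\cdot\eta)^r\hat\chi(\xi-\eta),
$$
respectively. If $v$ has compact support and $u$ is its unitary inverse Fourier transform, then
\begin{equation}\label{TP}
\langle v,T_fv\rangle=\int f|u|^2dx,\qquad\langle v,P_rv\rangle=\int_\Omega|D^ru|^2dx\leq\int|\xi|^{2r}|v|^2d\xi.
\end{equation}
We denote by $\|\cdot\|$ and $\|\cdot\|_{HS}$ the operator and Hilbert--Schmidt norms, and by $X_\pm\geq0$ the positive and negative parts of a self-adjoint operator $X$. If $\Pi$ is an orthogonal projection of rank at most $n$, then
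\begin{equation}\label{rank}
|\tr\Pi T|\leq n\|T\|,\qquad|\tr\Pi T|\leq\sqrt n\,\|T\|_{HS}.
\end{equation}

\section{Asymptotically sharp upper bounds with mass constraint}\label{sec:mass}

This section is devoted to the following theorem.

\begin{thm}\label{main}
Let $m\geq1$ and $\delta\in\,]0,1/2[$. There exists $N_0$, depending only on $m$ and $\delta$, such that for all $N\geq N_0$, all bounded open sets $\Omega\subset\R^N$, all $\rho\in\mathcal R$ and all $j\geq1$,
\begin{equation}\label{mainineq}
\mu_{j+1}[\rho]\leq(2\pi)^{2m}\frac{|\Omega|}{\int_\Omega\rho\,dx}\left(\frac{(1+N^{-\delta})j}{\omega_N|\Omega|}\right)^{\frac{2m}N}.
\end{equation}
\end{thm}

\begin{rem}
Let $m=1$ and let $\Omega$ be a domain of class $C^2$. Its Steklov eigenvalues $0=\sigma_1<\sigma_2\leq\cdots$ are limits of Neumann eigenvalues with densities of mass $|\partial\Omega|$ concentrating at the boundary \cite{lamberti}. Hence \eqref{mainineq} also holds with $\sigma_{j+1}$ and $|\partial\Omega|$ in place of $\mu_{j+1}[\rho]$ and $\int_\Omega\rho\,dx$.
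\end{rem}

Throughout the section we fix $\gamma\in\,]0,1/10]$. The letter $C$ stands for constants depending only on $m$ and $\gamma$, and $N$ is assumed to be large in terms of $m$ and $\gamma$. We write $n=n(V)$ and $W=W(V)$, and in Subsections \ref{sub:conc}--\ref{sub:rem} we assume that
\begin{equation}\label{standing}
\int_\Omega V\,dx=|\Omega|,\qquad n\leq W=\frac{\omega_N|\Omega|}{(2\pi)^N}.
\end{equation}

\subsection{Removal of the concentrated mass}\label{sub:conc}

A standard stopping time argument with cubes shows that, under \eqref{standing}, very little mass can be highly concentrated.

\begin{lemma}\label{conc}
There exists a measurable function $U$ with $0\leq U\leq V$ such that
\begin{enumerate}[i)]
\item $\int U\,dx\geq(1-N^{-2})|\Omega|$;
\item $\int U|u|^2dx\leq CN^{5m}\|u\|_{L^2}^2$ whenever $\hat u$ is supported in $\{|\xi|\leq4\}$;
\item $(2\pi)^{-N}\int_{|q|\leq4}|\hat U(q)|^2dq\leq CN^{5m}|\Omega|$.
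\end{enumerate}
\end{lemma}

\begin{proof}
Consider nested dyadic grids whose cubes of generation $k\geq0$ have side $\ell_k=2^{-k}/N$. Given a cube of side $\ell$, let $\zeta$ be a product of $N$ one-dimensional cut-off functions, each with values in $[0,1]$, equal to $1$ on the corresponding edge and vanishing at distance $\ell/(2N)$ from it. The support of $\zeta$ has volume at most $e\ell^N$, and $|\partial^\alpha\zeta|\leq C(N/\ell)^m$ for $|\alpha|=m$. Since $\sum_{|\alpha|=m}m!/\alpha!=N^m$, we get
$$
\int|D^m\zeta|^2dx\leq\Theta\ell^{N-2m},\qquad\Theta=CN^{3m}.
$$
Call the cube {\it heavy} if the integral of $V$ over it exceeds $\Theta\ell^{N-2m}$. In this case \eqref{form} is positive at $\zeta$. The cubes of one generation can be divided into $2^N$ classes, within each of which the cut-off functions have disjoint supports. So each generation has at most $2^Nn$ heavy cubes.

As $V$ is bounded, sufficiently small cubes are not heavy. Every heavy cube of generation $0$ is therefore a finite union of non-heavy cubes with a heavy parent. The integral of $V$ over all heavy cubes of generation $0$ is thus at most
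$$
\sum_{k\geq0}2^Nn\cdot2^N\Theta\,\ell_{k+1}^{N-2m}\leq4^N\Theta N^{2m-N}n\leq N^{-2}|\Omega|,
$$
where we used $n\leq W\leq|\Omega|$. Let $U$ be zero on these cubes and equal to $V$ elsewhere. Then $i)$ holds, and the mean of $U$ on each cube of generation $0$ is at most $\Theta N^{2m}$.

On an interval $I$ of length $\ell=1/N$ we have $|f(x)|\leq\ell^{-1/2}\|f\|_{L^2(I)}+\ell^{1/2}\|f'\|_{L^2(I)}$, and hence
$$
\ell\sup_I|f|^2\leq\Big(1+\frac1N\Big)\int_I\Big(|f|^2+\frac1N|f'|^2\Big)dx.
$$
We apply this in each variable, sum over the cubes of generation $0$ and use Plancherel's theorem. This gives
$$
\int U|u|^2dx\leq\frac{e\,\Theta N^{2m}}{(2\pi)^N}\int\prod_{k=1}^N\Big(1+\frac{\xi_k^2}N\Big)|\hat u|^2d\xi.
$$
The product is at most $e^{|\xi|^2/N}$, which proves $ii)$. Finally, define $u$ by $\hat u=\one_{\{|q|\leq4\}}\hat U$. By the Cauchy--Schwarz inequality and $ii)$,
$$
\|u\|_{L^2}^2=\int Uu\,dx\leq|\Omega|^{1/2}(CN^{5m})^{1/2}\|u\|_{L^2},
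$$
which is $iii)$.
\end{proof}

\subsection{A virial inequality}\label{sub:virial}

We use the variable
$$
y=y(\xi):=\frac N2(|\xi|^2-1).
$$
For all $s\in\R$,
\begin{equation}\label{vol}
|\{y<s\}|=\omega_N(1+2s/N)_+^{N/2}\leq\omega_Ne^s.
\end{equation}
Let $\beta=(1-\gamma)/2$. We fix smooth functions $\phi,\psi$ on $\R$ as follows. The function $\phi$ vanishes on $]-\infty,0]$ and satisfies $0\leq\phi'\leq\beta$, with $\phi'=\beta$ on $[1,+\infty[$. The function $\psi$ has values in $[0,1]$, equals $1$ on $]-\infty,0]$ and vanishes on $[1,+\infty[$. We set
$$
A(\xi):=e^{-\phi(y)}\psi(y-\sqrt N).
$$
Then $A=1$ on the unit ball $B_1$ and $0\leq A\leq\min(1,2e^{-\beta y_+})$. Moreover $A$ is supported in the closed ball $B$ of radius $R$, where $R^2=1+4N^{-1/2}\leq4$. The next lemma is the source of the small factor in the remainder.

\begin{lemma}\label{overlap}
For all $q\in\R^N$,
$$
J(q):=\int A(\xi+q/2)^2A(\xi-q/2)^2d\xi\leq C\omega_Ne^{-N|q|^2/8}.
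$$
\end{lemma}

\begin{proof}
Let $\alpha=N|q|^2/8$. Since $y(\xi+q/2)+y(\xi-q/2)=2(y(\xi)+\alpha)$, the integrand is at most $16e^{-4\beta(y+\alpha)_+}$. By \eqref{vol},
$$
\int e^{-4\beta(y+\alpha)_+}d\xi=\int_0^\infty4\beta e^{-4\beta s}|\{y<s-\alpha\}|\,ds\leq\frac{4\beta}{4\beta-1}\,\omega_Ne^{-\alpha},
$$
where $4\beta\geq9/5$.
\end{proof}

We now introduce
$$
Q:=T_U-P_m,\qquad X:=AQA,\qquad S:=\tfrac12A\big(|\xi|^2P_{m-1}+P_m\big)A.
$$
The operator $X$ is self-adjoint. Its kernel is smooth and compactly supported, so it is of trace class. Let $\Pi$ be its spectral projection on $]0,+\infty[$. If $v\neq0$ belongs to the range of $\Pi$, then by \eqref{TP} the form \eqref{form} is positive at the inverse Fourier transform of $Av$. Hence $\Pi$ has rank at most $n$. From \eqref{TP} and Lemma \ref{conc} we also have
\begin{equation}\label{norms}
\|\one_BP_r\one_B\|\leq R^{2r},\qquad\|S\|\leq R^{2m},\qquad\|\one_BQ\one_B\|\leq CN^{5m}.
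\end{equation}

Since $\nabla y=N\xi$ and $\Delta y=N^2$, we can write
\begin{equation}\label{derA}
\nabla A=-NwA+a,\qquad\Delta A=N^2gA+a_0,\qquad w:=\phi'(y)\,\xi\,\one_B.
\end{equation}
Here $|w|\leq1$ and $|g|\leq C$. The functions $a$ and $a_0$ contain the derivatives of $\psi$; they are supported in $B$ and bounded by $CN^2e^{-\beta\sqrt N}$. By \eqref{norms}, the sum of all terms involving $a$ or $a_0$ in each formula below has norm at most $1/N$. We denote such a sum by $\mathcal O$, so that $|\tr\Pi\mathcal O|\leq W/N$. We note that
\begin{equation}\label{weight}
1-2\xi\cdot w=1\ \text{ on }B_1,\qquad1-2\xi\cdot w\geq1-2\beta R^2\geq\gamma/2\ \text{ on }\R^N.
\end{equation}

For a vector $b=(b_1,\dots,b_N)$ equal to $\xi$, $w$ or $i\partial$, we put
\begin{equation}\label{defD}
\D(b):=\sum_{k=1}^N\tr\Pi[b_k,[b_k,X]].
\end{equation}
These numbers are non-negative by Lemma \ref{comm}.

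\begin{lemma}\label{virial}
We have
\begin{equation}\label{virialineq}
N\tr\big(X_+(1-2\xi\cdot w)\big)\leq2m|\tr\Pi S|+\mathcal E,
\end{equation}
where
$$
\mathcal E:=\tfrac12\D(\xi)^{1/2}\big(\D(i\partial)^{1/2}+N\D(w)^{1/2}\big)+W/N.
$$
\end{lemma}

\begin{proof}
Taking the commutator with $\partial_k$ amounts to applying $\partial_{\xi_k}+\partial_{\eta_k}$ to the kernel. Thus $[\partial_k,T_U]=0$ and
\begin{equation}\label{Pk}
P^{(k)}:=[\partial_k,P_m]=m(\xi_kP_{m-1}+P_{m-1}\xi_k).
\end{equation}
From \eqref{derA} and the identity $\sum_k\xi_kP_{m-1}\xi_k=P_m$ we obtain
$$
\sum_k\xi_k[\partial_k,X]=-N\sum_k\xi_k(w_kX+Xw_k)-2mS+\mathcal O.
$$
Since $\Pi X=X\Pi=X_+$,
$$
\sum_k\tr\Pi\xi_k(w_kX+Xw_k)=2\tr(X_+\,\xi\cdot w)+\sum_k\tr\Pi[\xi_k,X]w_k.
$$
Inserting these two formulas in \eqref{comm1} and using \eqref{comm2}, we get \eqref{virialineq}.
\end{proof}

\subsection{Estimate of the remainder}\label{sub:rem}

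Call an operator $\Gamma$ {\it admissible} if $0\leq\Gamma\leq1$ and $\tr\Gamma\leq n$. We define
$$
\|X\|_*:=\sup\{|\tr X\Gamma|:\Gamma\text{ admissible}\},\qquad H:=N\|X\|_*+W.
$$
Both $\Pi$ and $\sum_kw_k\Pi w_k$ are admissible. Therefore
\begin{equation}\label{adm}
\tr X_+\leq\|X\|_*,\qquad\Big|\sum_k\tr\Pi w_kXw_k\Big|\leq\|X\|_*.
\end{equation}

\begin{lemma}\label{double}
We have
$$
\D(w)\leq CN^{-1}H,\qquad\D(i\partial)\leq CNH,\qquad\D(\xi)\leq CN^{\gamma-2}H.
$$
Consequently $\mathcal E\leq CN^{(\gamma-1)/2}H$.
\end{lemma}

\begin{proof}
{\it Step 1.} By \eqref{adm},
$$
\D(w)=2\tr(X_+|w|^2)-2\sum_k\tr\Pi w_kXw_k\leq4\|X\|_*.
$$

{\it Step 2.} By Leibniz's rule and \eqref{derA},
\begin{multline*}
\sum_k[\partial_k,[\partial_k,X]]=N^2\Big(gX+Xg+2\sum_kw_kXw_k\Big)\\
+2N\s_kA\big(w_kP^{(k)}+P^{(k)}w_k\big)A-\sum_kA[\partial_k,P^{(k)}]A+\mathcal O,
\end{multline*}
where $\s_k$ denotes summation over $k$. By \eqref{adm}, the trace of $\Pi$ against the first term is at most $CN^2\|X\|_*$ in absolute value. From \eqref{Pk} we find that, on $B$,
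\begin{align*}
\sum_kw_kP^{(k)}&=m\phi'(y)\big(|\xi|^2P_{m-1}+P_m\big),\\
\sum_k[\partial_k,P^{(k)}]&=2mNP_{m-1}+m(m-1)\big(|\xi|^2P_{m-2}+P_{m-2}|\xi|^2+2P_{m-1}\big),
\end{align*}
the last summand being absent if $m=1$. By \eqref{norms}, the second and third terms have norm at most $CN$. Hence $\D(i\partial)\leq C(N^2\|X\|_*+NW)=CNH$.

{\it Step 3.} The operator $\sum_k[\xi_k,[\xi_k,X]]$ has kernel $|\xi-\eta|^2X(\xi,\eta)$. Fix an integer $M\geq1$ with $\gamma(2M+2)\geq5m+2$. For $s\geq0$ we have
\begin{equation}\label{expand}
s=\sum_{r=1}^M\frac{(1-e^{-s})^r}r+h(s),\qquad0\leq h(s)\leq s^{M+1},
\end{equation}
because $h(0)=0$ and $h'(s)=(1-e^{-s})^M$. We use \eqref{expand} with $s=t|\xi-\eta|^2$ and $t=N^{1-\gamma}$.

For $\tau\geq0$, the operator with kernel $e^{-\tau|\xi-\eta|^2}X(\xi,\eta)$ is an average of the operators $e^{iz\cdot\xi}Xe^{-iz\cdot\xi}$ with respect to a probability measure in $z$. Its trace against $\Pi$ is thus of the form $\tr X\Gamma$ with $\Gamma$ admissible. Expanding the powers in \eqref{expand} and using \eqref{rank}, we get
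\begin{equation}\label{tD}
t\,\D(\xi)\leq C\|X\|_*+\sqrt W\,\|Y\|_{HS},
\end{equation}
where $Y$ has kernel $h(t|\xi-\eta|^2)X(\xi,\eta)$. This kernel vanishes for $|\xi-\eta|>4$. By Lemma \ref{overlap}, Lemma \ref{conc} $iii)$ and Plancherel's theorem,
\begin{align*}
\|Y\|_{HS}^2&\leq\frac C{(2\pi)^{2N}}\int_{|q|\leq4}(t|q|^2)^{2M+2}\big(|\hat U(q)|^2+|\hat\chi(q)|^2\big)J(q)\,dq\\
&\leq CN^{5m}W\sup_q\,(t|q|^2)^{2M+2}e^{-N|q|^2/8}\\
&\leq CN^{5m-\gamma(2M+2)}W\leq CN^{-2}W.
\end{align*}
Now \eqref{tD} gives $t\,\D(\xi)\leq CH/N$, which is the third estimate. The bound for $\mathcal E$ follows from the three estimates and $W\leq H$.
\end{proof}

It remains to control $H$. Here we use that $U$ is non-negative.

\begin{lemma}\label{Hbound}
We have $H\leq CN^{2\gamma}W$.
\end{lemma}

\begin{proof}
Let $L=\log N$ and $E=\{y\leq L\}$, and let $\Gamma$ be admissible. Since $X_-\geq0$,
$$
X_-\leq2\,\one_EX_-\one_E+2\,\one_{E^c}X_-\one_{E^c}.
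$$
Moreover $X_-=X_+-X\leq X_++AP_mA$, and $A^2\leq4N^{\gamma-1}$ on $E^c$. It follows that
\begin{align*}
\tfrac12\tr X_-\Gamma&\leq\tr(X_-\one_E)+\tr(X_+\one_{E^c})+CnN^{\gamma-1}\\
&=\tr X_+-\tr(X\one_E)+CnN^{\gamma-1}.
\end{align*}
The diagonal of the kernel of $X$ is
\begin{equation}\label{diag}
X(\xi,\xi)=(2\pi)^{-N}A(\xi)^2\Big(\int U\,dx-|\Omega||\xi|^{2m}\Big).
\end{equation}
On $E$ we have $|\xi|^{2m}\leq1+CL/N$ and $A^2\leq4N^\gamma e^{-y_+}$. By \eqref{vol},
$$
\int_Ee^{-y_+}d\xi\leq\int_0^\infty e^{-s}\omega_Ne^{\min(s,L)}ds=\omega_N(L+1).
$$
Together with Lemma \ref{conc} $i)$, this yields $-\tr(X\one_E)\leq CN^{\gamma-1}L^2W$. Since $|\tr X\Gamma|\leq\max(\tr X_+,\tr X_-\Gamma)$, we conclude that
$$
H\leq2N\tr X_++CN^{2\gamma}W.
$$
On the other hand, \eqref{virialineq}, \eqref{weight}, \eqref{norms} and Lemma \ref{double} give
$$
\frac\gamma2N\tr X_+\leq CW+CN^{(\gamma-1)/2}H.
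$$
Hence $H\leq CN^{2\gamma}W+CN^{(\gamma-1)/2}H$. As $H$ is finite and $N$ is large, the last term can be absorbed in the left-hand side.
\end{proof}

The previous lemmas combine into the inequality from which both our theorems follow.

\begin{lemma}\label{key}
Under assumption \eqref{standing},
$$
|\tr\Pi S|\geq\big(1-CN^{(5\gamma-1)/2}\big)W.
$$
\end{lemma}

\begin{proof}
By \eqref{weight}, \eqref{diag} and Lemma \ref{conc} $i)$,
\begin{align*}
\tr\big(X_+(1-2\xi\cdot w)\big)&\geq\tr(X_+\one_{B_1})\geq\tr(X\one_{B_1})\\
&\geq\Big(1-N^{-2}-\frac N{N+2m}\Big)W.
\end{align*}
The left-hand side of \eqref{virialineq} is therefore at least $2m(1-C/N)W$. By Lemmas \ref{double} and \ref{Hbound}, $\mathcal E\leq CN^{(5\gamma-1)/2}W$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sub:end}

Choose $\gamma\in\,]0,1/10]$ such that $\delta':=(1-5\gamma)/2>\delta$. We claim that, for all $\Omega$ and $V$,
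\begin{equation}\label{counting}
n(V)\geq(1-CN^{-\delta'})W(V).
\end{equation}
This is obvious if $n(V)>W(V)$. Otherwise \eqref{standing} holds after scaling. By \eqref{rank} and \eqref{norms},
$$
|\tr\Pi S|\leq nR^{2m}\leq(1+CN^{-1/2})n,
$$
and \eqref{counting} follows from Lemma \ref{key}.

Now let $\mu$ be the right-hand side of \eqref{mainineq}, so that $W(\mu\rho)=(1+N^{-\delta})j$. For large $N$ we have $(1-CN^{-\delta'})(1+N^{-\delta})>1$. Hence $n(\mu\rho)>j$, and \eqref{count} gives \eqref{mainineq}.\qed

\section{P\'olya's inequality for the first eigenvalues}\label{sec:exact}

If the Weyl term is not too large, the isoperimetric inequality prevents $\Omega$ from being thick at the relevant length scale. The Hilbert--Schmidt norm of $S$ then gives more information than its operator norm, and the loss in \eqref{mainineq} can be removed.

\begin{thm}\label{exact}
Let $m\geq1$. There exist $N_0$ and $c>0$, depending only on $m$, such that for all $N\geq N_0$, all bounded open sets $\Omega\subset\R^N$ and all $\rho\in\mathcal R$,
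$$
\mu_{j+1}[\rho]\leq(2\pi)^{2m}\frac{|\Omega|}{\int_\Omega\rho\,dx}\left(\frac j{\omega_N|\Omega|}\right)^{\frac{2m}N}\qquad\text{for }1\leq j\leq(cN)^{N/2}.
$$
\end{thm}

\begin{proof}
We take $\gamma=1/10$ and first show that \eqref{standing} forces $W$ to be large. The kernel of $S$ is bounded in absolute value by $C(2\pi)^{-N}A(\xi)A(\eta)|\hat\chi(\xi-\eta)|$. By Lemma \ref{overlap},
$$
\|S\|_{HS}^2\leq C\kappa W,\qquad\kappa:=\frac1{(2\pi)^N|\Omega|}\int|\hat\chi(q)|^2e^{-N|q|^2/8}dq.
$$
Lemma \ref{key} and \eqref{rank} give $W/2\leq\sqrt W\|S\|_{HS}$. Hence $\kappa\geq\kappa_0$ for some $\kappa_0>0$ depending only on $m$.

By Plancherel's theorem, $\kappa$ is the probability that $x+z\in\Omega$, where $x$ is uniformly distributed in $\Omega$ and $z$ is an independent centred Gaussian vector with covariance $\frac N4I$. By the Riesz rearrangement inequality \cite[Theorem 3.7]{ll}, this probability does not decrease if $\Omega$ is replaced by the centred ball of the same volume. Let $r$ be the radius of this ball. If $|x+z|<r$, then at least one of the events
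$$
|z|^2<\frac{N^2}8,\qquad r^2-|x|^2>\frac{N^2}{16},\qquad2|x\cdot z|>\frac{N^2}{16}
$$
occurs. Now $|z|^2$ has mean $N^2/4$ and variance $N^3/8$. The mean of $r^2-|x|^2$ is $2r^2/(N+2)$, and the mean of $(2x\cdot z)^2$ is at most $Nr^2$. The inequalities of Chebyshev and Markov give
$$
\kappa\leq\frac8N+\frac{288\,r^2}{N^3}.
$$
Since $\omega_N\geq(2/\sqrt N)^N$, we have $W=\omega_N^2r^N(2\pi)^{-N}\geq(2r/(\pi N))^N$. Therefore
$$
\kappa_0\leq\frac{8+720\,W^{2/N}}N.
$$
For large $N$ this implies $W^{2/N}>2cN$, with $c=\kappa_0/2000$.

By scaling, we have proved that $n(V)>W(V)$ whenever $W(V)\leq(2cN)^{N/2}$. Given $1\leq j\leq(cN)^{N/2}$, choose $\mu$ such that $W(\mu\rho)=j$. Then $n(\mu\rho)>j$, and the theorem follows from \eqref{count}.
\end{proof}

\appendix

\section{Two commutator inequalities}\label{app}

The following lemma is proved by the usual symmetrization of sum rules, as in \cite{hs,lp}, followed by the Cauchy--Schwarz inequality.

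\begin{lemma}\label{comm}
Let $X$ be a self-adjoint operator on $L^2(\R^N)$ with kernel in $C_c^\infty$, and assume that its spectral projection $\Pi$ on $]0,+\infty[$ has finite rank. Let $w$ be a bounded real vector field, and let $\D$ be defined by \eqref{defD}. Then $\D(\xi)$, $\D(w)$ and $\D(i\partial)$ are non-negative, and
\begin{align}
\Big|N\tr X_++\re\sum_k\tr\Pi\xi_k[\partial_k,X]\Big|&\leq\tfrac12\D(\xi)^{1/2}\D(i\partial)^{1/2},\label{comm1}\\
\Big|\re\sum_k\tr\Pi[\xi_k,X]w_k\Big|&\leq\tfrac12\D(\xi)^{1/2}\D(w)^{1/2}.\label{comm2}
\end{align}
\end{lemma}

\begin{proof}
Let $(u_l)_{l\geq1}$ be an orthonormal basis with $Xu_l=E_lu_l$, where $E_l>0$ precisely for $l\leq d$. The functions $u_1,\dots,u_d$ belong to $C_c^\infty$. Hence the numbers $b_{lj}=\langle u_l,bu_j\rangle$ are defined and square summable in $l$ for $j\leq d$ and $b\in\{\xi_k,w_k,\partial_k\}$. For $b\in\{\xi_k,w_k,i\partial_k\}$ we have
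\begin{equation}\label{sumrule}
\tr\Pi[b,[b,X]]=2\sum_{j\leq d}\sum_l(E_j-E_l)|b_{lj}|^2=2\sum_{j\leq d<l}(E_j-E_l)|b_{lj}|^2,
\end{equation}
because the terms with $j,l\leq d$ cancel in pairs. This proves non-negativity.

Fix $k$ and put $c_{jl}=\re\,\overline{(\xi_k)_{lj}}\,(\partial_k)_{lj}$. Then $c_{jl}=-c_{lj}$ for $j,l\leq d$, and integration by parts gives
$$
\sum_lc_{jl}=\re\langle\xi_ku_j,\partial_ku_j\rangle=-\tfrac12.
$$
Writing $E_j-E_l=2E_j-(E_j+E_l)$, we find
$$
\re\tr\Pi\xi_k[\partial_k,X]=\sum_{j\leq d}\sum_l(E_j-E_l)c_{jl}=-\tr X_+-\sum_{j\leq d<l}(E_j+E_l)c_{jl}.
$$
For $j\leq d<l$ we have $|E_j+E_l|\leq E_j-E_l$. Summing over $k$ and applying the Cauchy--Schwarz inequality together with \eqref{sumrule}, we obtain \eqref{comm1}.

Similarly,
$$
\re\tr\Pi[\xi_k,X]w_k=-\sum_{j\leq d}\sum_l(E_j-E_l)\re\,\overline{(\xi_k)_{lj}}\,(w_k)_{lj}.
$$
Here the real part is symmetric in $j,l\leq d$, so only the terms with $l>d$ survive. The Cauchy--Schwarz inequality and \eqref{sumrule} now give \eqref{comm2}.
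\end{proof}

\end{document}
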